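\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\tilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sg}[1]{\|#1\|_{\mathrm{sg}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title{Expander Decomposition with Nearly Optimal Overhead\\ in Near-Linear Time Using a Momentum Walk}
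\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $(\phi,\epsilon)$-expander decomposition splits a graph with $n$ vertices and $m$ edges into clusters of conductance at least $\phi$ by deleting at most $\epsilon m$ edges. We compute one with $\epsilon=O(\phi\log n\sqrt{\log\log n})$ in randomized $\tO(m)$ time. This is within $O(\sqrt{\log\log n})$ of the best possible. The previous bounds were $O(\phi\log^2 n)$ in near-linear time [Agassy, Dorfman, Kaplan], $O(\phi\log^{3/2}n)$ in time $\tO(m+n^{1+\varepsilon})$ [Henzinger, M\"unk, R\"acke], and $O(\phi\log n\log\log n)$ in polynomial time [Anand].

The main tool is a new matching player. It computes a vector-valued flow and sends particles along it, each steered by its own Gaussian momentum. The same tool gives an $O(\sqrt{\log n})$-approximation of conductance in $\tO(m)$ time. We also show that the remaining factor $\sqrt{\log\log n}$ is unavoidable for a single step that either partitions the graph or embeds an expander in it. This disproves Anand's conjecture on the fine-grained flow-cut gap.
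\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple unweighted graph with $n$ vertices and $m$ edges. Its \emph{conductance} $\Phi(G)$ is the minimum of $|E(S,V\setminus S)|/\vol(S)$ over nonempty sets $S$ with at most half of the volume, where volume is the sum of degrees. A \emph{$(\phi,\epsilon)$-expander decomposition} is a partition of $V$ into clusters of conductance at least $\phi$ with at most $\epsilon m$ edges between clusters. We call $\epsilon/\phi$ its \emph{overhead}. Repeatedly removing sparsest cuts gives overhead $O(\log n)$, and the hypercube shows that this cannot be improved in general~\cite{AALG}.

Fast algorithms have paid considerably more. Saranurak and Wang~\cite{SW} obtained overhead $O(\log^3n)$ in $\tO(m/\phi)$ time. Agassy, Dorfman and Kaplan~\cite{ADK} (abbreviated as ADK) lowered it to $O(\log^2n)$, and fair cuts~\cite{LNPS} bring the running time of both algorithms to $\tO(m)$. Vaughn~\cite{Vaughn} gave faster algorithms with the same overhead. Henzinger, M\"unk and R\"acke~\cite{HMR} reached $O(\log^{3/2}n/\sqrt\varepsilon)$ in time $\tO(m+n^{1+\varepsilon})$, also for weighted graphs. In polynomial time, Bansal, Jambulapati and Saranurak~\cite{BJS} obtained $\log^{1+o(1)}n$, and Anand~\cite{Anand} obtained $O(\log n\log\log n)$. These last two algorithms solve multicommodity flow problems, and their clusters have the stronger property of being flow expanders.

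\smallskip\noindent
{\bf Cut-matching:} The near-linear algorithms rest on the game of Khandekar, Rao and Vazirani~\cite{KRV}. A cut player embeds the vertices in Euclidean space and projects them on a random line. A matching player then routes a matching between the two ends of the line, or finds a sparse cut. Being far apart on the line only guarantees a $1/\log n$ fraction of the typical squared distance in the space. Accordingly, the spectral cut player of~\cite{OSVV} approximates conductance within $O(\log n)$, and the recursion of ADK multiplies this by another $\log n$. Sherman~\cite{She09} chains matchings to approach the $O(\sqrt{\log n})$ ratio of Arora, Rao and Vazirani~\cite{ARV}. His ratio $O(\sqrt{\log n/\varepsilon})$ needs $\tO(n^\varepsilon)$ flow computations, and \cite{HMR} lists this as the best known tradeoff.

\smallskip\noindent
{\bf Our contribution:} We obtain overhead $O(\log n\sqrt{\log\log n})$ in $\tO(m)$ time, for every $\phi$ (Theorem~\ref{thm:main}). For conductance in unweighted graphs this improves all the bounds above. There are three ingredients.

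(1) Our matching player does not project. It routes the embedding itself, as a vector-valued demand, and uses the flow to drive a random walk with momentum. A short argument shows that this walk travels far in the embedding. On its own this approximates conductance within $O(\sqrt{\log n})$ in $\tO(m)$ time (Theorem~\ref{thm:conductance}).

(2) When routing fails, we return a partition into possibly many parts, whose cost is proportional to its \emph{entropy}. Entropies add up to $O(\log n)$ over the recursion.

(3) The embedding may have structure at $J=O(\log\log n)$ different scales. We route each scale in its own coordinates, so the $J$ congestions add in squares and we lose only $\sqrt J$.

We do not reach the optimal overhead $O(\log n)$, and whether it is achievable even in polynomial time remains open here. We do prove that the direct route to it is closed. In some graphs, every partition is more expensive per unit of entropy, by a factor $\Omega(\sqrt{\log\log n})$, than the expansion that any embedded expander certifies (Theorem~\ref{thm:lower}). This refutes a conjecture of Anand~\cite[Section 1.4]{Anand}. It does not rule out an analysis that amortizes over several steps.

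\smallskip\noindent
{\bf Further related work:} Charging a cut to the logarithmic shrinkage of its parts goes back to Seymour~\cite{Sey} and is the basis of~\cite{BJS,Anand}. Closest to ingredient (3) is Hajiaghayi's polynomial-time construction of tree cut sparsifiers of quality $O(\log n\sqrt{\log\log n})$~\cite{Haj}. It uses semidefinite programming and relative entropy, and its square root also comes from adding squares over $O(\log\log n)$ ranges. That method may well yield our overhead in polynomial time, but it does not aim at fast algorithms. Other recent work on fast separator algorithms and cut-matching games includes~\cite{KSJ,SJ}.

Several of our components adapt known ideas. The walk is a graph analogue of lifted and piecewise deterministic samplers~\cite{DHN,BVD}. The split into scales is the hierarchical total-variation decomposition of~\cite{TNV}, computed with Sherman's preconditioning~\cite{She13}. The partitions come from correlated sampling~\cite{KT} applied to Gaussians, a relative of Euclidean ball carving~\cite{CCGGP}. The cut player uses the potential of~\cite{OSVV,ADK} and penalizes outliers as in~\cite{OV}. As in~\cite{HMR}, vertices are removed only after the game ends.

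\smallskip
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:walk} introduces the walk. Section~\ref{sec:game} states the main theorems and describes the two players, and Section~\ref{sec:analysis} analyzes them. Appendix~\ref{app:rec} carries out the recursion, Appendices~\ref{app:split} and~\ref{app:part} implement two subroutines, and Appendix~\ref{app:lower} proves the lower bound.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ is the number of vertices of the original input and is assumed large. The notation $\tO$ hides powers of $\log n$. ``With high probability'' (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$, and such statements include the running time. We use exact real arithmetic and exact sampling from standard distributions.

For $A\subseteq V$, the graph $G\{A\}$ is $G[A]$ with self-loops added to keep all degrees unchanged. Thus $\Phi(G[A])\ge\Phi(G\{A\})$. Single vertices count as expanders. Except in the recursion, $G=(V,E)$ denotes a connected graph that may have self-loops, with degrees $d(x)$ and volume $M\le n^2$. We write $\pi(x)=d(x)/M$ and $\partial(S)=|E(S,V\setminus S)|$.

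\begin{definition}[Entropy]
For a partition $\cP$ of $V$, let $\cut(\cP)$ be the number of edges between different parts, and let $H(\cP)=\sum_{S\in\cP}\pi(S)\ln(1/\pi(S))\le\ln n$.
\end{definition}

\begin{definition}[Fields and flows]
A \emph{field} is a map $f:V\to\RR^D$. It is \emph{centered} if $\EE_\pi f=0$. With $|\cdot|$ the Euclidean norm, put $\ip fh=\EE_\pi[f\cdot h]$, $\|f\|^2=\ip ff$, $\|f\|_\infty=\max_x|f(x)|$, and
\[\TV(f)=\frac1M\sum_{\{x,y\}\in E}|f(x)-f(y)|.\]
A \emph{flow} assigns vectors $F(x,y)=-F(y,x)\in\RR^D$ to the edges. Put $\|F\|_\infty=\max|F(x,y)|$ and $\dv F(x)=\frac1{d(x)}\sum_yF(x,y)$. The field $\dv F$ is centered.
\end{definition}

\begin{definition}[Subgaussian norm]
For a centered field $h$, let $\sg h$ be the least $\sigma\ge 0$ such that $\EE_\pi e^{\theta\cdot h}\le e^{\sigma^2|\theta|^2/2}$ for all $\theta\in\RR^D$.
\end{definition}

\begin{fact}\label{fact:sg}
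$\sg\cdot$ is a norm, and $\sg h\le\|h\|_\infty$. Every distribution $\nu$ on $V$ satisfies $|\EE_\nu h|^2\le2\sg h^2\,\mathrm{KL}(\nu\|\pi)$. In particular $\|h\|\le\sqrt{2\ln n}\,\sg h$.
\end{fact}
\begin{proof}
The first two claims are H\"older's inequality and Hoeffding's lemma. For the third, optimize over $\theta$ in $\EE_\nu[\theta\cdot h]\le\mathrm{KL}(\nu\|\pi)+\ln\EE_\pi e^{\theta\cdot h}$. For the last, take $\nu$ to be the point mass at $x$ and average over $x\sim\pi$.
\end{proof}

\begin{definition}[Gaussian information]
For a field $z$ and $s>0$, draw $x\sim\pi$ and an independent standard Gaussian $g$, and let $\xi=sz(x)+g$. We denote the mutual information $I(x;\xi)$, in nats, by $\cI_s(z)$.
\end{definition}

The I-MMSE formula~\cite{GSV} states that $\cI_s(z)=\frac12\int_0^{s^2}\mathrm{mmse}(t)\,dt$, where $\mathrm{mmse}(t)$ is the mean squared error of the best estimate of $z(x)$ from $\sqrt t\,z(x)+g$. This error is nonincreasing in $t$, so
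\begin{equation}\label{eq:mmse}
\EE\,\big|z(x)-\EE[z(x)\mid\xi]\big|^2\le2\cI_s(z)/s^2 .
\end{equation}

We use two results on undirected networks with $m'$ edges and polynomially bounded capacity ratio.

\begin{theorem}[\cite{RST,Peng}; see {\cite[Theorem 3.2]{LNPS}}]\label{thm:approx}
In $\tO(m')$ time one can w.h.p.\ compute a family $\mathcal C$ of vertex sets, with each vertex in $O(\log n)$ of them, that has the following property for some $\alpha=\log^{O(1)}n$. If a scalar demand $b$ with total zero satisfies $|b(S)|\le\capa(S)$ for all $S\in\mathcal C$, where $\capa(S)$ is the capacity leaving $S$, then $b$ is routable with congestion $\alpha$. A routing with congestion $2\alpha$ can then be found w.h.p.\ in $\tO(m')$ time.
\end{theorem}

\begin{theorem}[Fair cuts~\cite{LNPS}; see {\cite[Theorem 3]{HMR}}]\label{thm:fair}
In $\tO(m')$ time one can w.h.p.\ find an $s$-$t$ cut and a feasible $s$-$t$ flow that sends at least half the capacity of every cut edge from the $s$-side to the $t$-side.
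\end{theorem}

Wherever we use these theorems, the final output can be checked. Repetition therefore gives high probability in terms of $n$, even on small clusters.

\section{Approximating conductance via a momentum walk}\label{sec:walk}

\subsection{The walk}

Let $F$ be a flow and $b=\dv F$. A particle has a position $x_t\in V$ and a momentum $\omega_t\in\RR^D$.
\begin{center}\fbox{\parbox{0.93\textwidth}{
The momentum walk of $F$:
\begin{itemize}
\item Initially $x_0\sim\pi$, and $\omega_0$ is an independent standard Gaussian.
\item While the particle is at $x$, its momentum changes according to $\frac{d}{dt}\omega_t=b(x)$.
\item It jumps from $x$ to a neighbor $y$ at rate $(F(x,y)\cdot\omega_t)_+/d(x)$. Jumps do not change $\omega_t$.
\end{itemize}}}\end{center}
Define the operator $K=K_F$ on fields by $Kf(x)=\int_0^1\EE[f(x_t)\mid x_0=x]\,dt$.

\begin{lemma}\label{lem:walk}
\begin{enumerate}
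\item For every $t$, the pair $(x_t,\omega_t)$ has the same law as $(x_0,\omega_0)$, and $(x_0,x_t)$ has the same law as $(x_t,x_0)$. Hence $K$ is self-adjoint and increases neither $\|\cdot\|$ nor $\sg\cdot$.
\item Each edge is traversed during $[0,1]$ with probability at most $\|F\|_\infty/M$.
\item $\sg{Kb}\le1$.
\item If $D$ and $\|b\|_\infty$ are polylogarithmic, the walk on $[0,1]$ can be simulated w.h.p.\ in time $\tO(1+\|F\|_\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $[0,t]$ we have $|\omega_s|\le|\omega_0|+t\|b\|_\infty$, so the rates are bounded and there are finitely many jumps. A trajectory is specified by $\omega_0$, its vertex sequence $y_0,\dots,y_a$ and its jump times $s_1<\dots<s_a$. Let $\lambda(x,\omega)$ be the total jump rate and $\gamma$ the standard Gaussian density. The density of the trajectory is
\[
\pi(y_0)\prod_{l=1}^a\frac{(F(y_{l-1},y_l)\cdot\omega_{s_l})_+}{d(y_{l-1})}\;\cdot\;\gamma(\omega_0)\exp\Big(-\int_0^t\lambda(x_s,\omega_s)\,ds\Big).
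\]
The reversed trajectory $s\mapsto(x_{t-s},-\omega_{t-s})$ obeys the same differential equation. For a fixed vertex sequence, reversal changes the parameters $(\omega_0,s_1,\dots,s_a)$ by an affine map of determinant $\pm1$. It preserves the part of the density before the dot, because $F$ is antisymmetric and $\pi$ is proportional to $d$. Moreover,
\[
\lambda(x_s,\omega_s)-\lambda(x_s,-\omega_s)=b(x_s)\cdot\omega_s=\tfrac{d}{ds}\tfrac12|\omega_s|^2 ,
\]
so $\gamma(\omega_t)\exp(-\int\lambda(x_s,-\omega_s))=\gamma(\omega_0)\exp(-\int\lambda(x_s,\omega_s))$. Thus reversal preserves the law of the walk, which gives both distributional claims. The norm bounds follow from Jensen's inequality.

(2) By (1), the expected number of traversals of $\{x,y\}$ is $\EE|F(x,y)\cdot\omega_0|/M\le|F(x,y)|/M$.

(3) We have $\omega_1=\omega_0+\int_0^1b(x_t)\,dt$ and $\EE[\omega_0\mid x_0]=0$. Therefore $Kb(x_0)=\EE[\omega_1\mid x_0]$. Since $\omega_1$ is a standard Gaussian, Jensen's inequality gives $\EE e^{\theta\cdot Kb(x_0)}\le e^{|\theta|^2/2}$.

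(4) Generate proposals at rate $\varrho=\|F\|_\infty(|\omega_0|+\|b\|_\infty)$. At each proposal, choose uniformly among the $d(x)$ edges and loops at the current vertex $x$. If the choice is an edge $\{x,y\}$, jump with probability $(F(x,y)\cdot\omega_t)_+/\varrho$. This produces the required rates and costs $O(D)$ per proposal.
\end{proof}

\subsection{Splitting a field}

Suppose that a field $v$ with $\|v\|=1$ satisfies $\beta v=\dv F$. Lemma~\ref{lem:walk}(3) and Fact~\ref{fact:sg} give $\|Kv\|\le\sqrt{2\ln n}/\beta$. So for $\beta$ a large multiple of $\sqrt{\log n}$, the two ends of the walk are at constant squared distance on average. This observation takes the place of the chaining arguments of~\cite{ARV,She09}.

In general only part of $v$ can be routed with the congestion we allow. The next lemma, proved in Appendix~\ref{app:split}, separates that part from a part of small total variation.

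\begin{lemma}[Splitting]\label{lem:split}
Let $r$ be a centered field with $\|r\|_\infty\le\Lambda$, and let $\beta,\eta,\kappa>0$. Assume that $D,\Lambda,\beta,1/\eta$ are at most polylogarithmic and that $\kappa,1/\kappa\le n^{O(1)}$. In $\tO(M)$ time we can w.h.p.\ find a centered field $z$ with $\|z\|_\infty\le2\Lambda$ and a flow $F$ with $\|F\|_\infty\le2\kappa$ such that
\[
\|\beta(r-z)-\dv F\|_\infty\le1\qquad\text{and}\qquad\frac\kappa\beta\TV(z)\le\ip z{r-z}+\eta .
\]
\end{lemma}

One application of this lemma per round of the game gives the following result. Its proof is in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:conductance}
There is a randomized algorithm that, given an unweighted graph $G$, w.h.p.\ finds a cut of conductance $O(\sqrt{\log n})\cdot\Phi(G)$ in $\tO(m)$ time.
\end{theorem}

\section{Expander decomposition via the momentum walk}\label{sec:game}

\subsection{Our contribution: paying for cuts with entropy}

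The following theorem replaces the cut-matching step of ADK.

\begin{theorem}\label{thm:step}
Given a connected graph $G$ of volume $M$ and $\phi\in(0,1]$, a randomized algorithm w.h.p.\ takes $\tO(M)$ time and returns one of the following.
\begin{enumerate}
\item A partition $\cP$ with $H(\cP)=\Omega(1/\log\log n)$ and $\cut(\cP)=O(\phi\sqrt{\log\log n})\cdot M\,H(\cP)$.
\item A set $A$ with $\vol(A)\ge M/2$, $\Phi(G\{A\})\ge\phi$ and $\partial(A)\le\phi M$.
\end{enumerate}
\end{theorem}

Applying it recursively (Appendix~\ref{app:rec}) gives our main result.

\begin{theorem}\label{thm:main}
Given an unweighted graph $G$ with $n$ vertices and $m$ edges and $\phi\in(0,1]$, a randomized algorithm w.h.p.\ takes $\tO(m)$ time and partitions the vertices into clusters $V_1,\dots,V_k$ such that $\Phi(G\{V_i\})\ge\phi$ for all $i$, and the number of inter-cluster edges is $O(\phi m\log n\sqrt{\log\log n})$.
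\end{theorem}

To \emph{embed} a weighted graph in $G$ means to route the weight of each of its edges between that edge's endpoints, as a separate commodity. The next theorem, proved in Appendix~\ref{app:lower}, shows that a step that certifies expansion by embedding an expander cannot improve on the factor in Theorem~\ref{thm:step}(1).

\begin{theorem}\label{thm:lower}
For infinitely many $n$ there are a $30$-regular graph $G$ on $n$ vertices and $\rho>0$ such that:
\begin{enumerate}
\item $\partial(S)\ge\rho\vol(S)\ln(n/|S|)$ whenever $0<|S|\le n/2$, and $\cut(\cP)=\Omega(\rho MH(\cP))$ for every partition $\cP$.
\item Embedding in $G$ any weighted graph with the same degrees and conductance $\Omega(1)$ requires congestion $\Omega(\sqrt{\log\log n}/\rho)$.
\end{enumerate}
\end{theorem}

A graph is a \emph{$\phi$-flow expander} if every multicommodity demand bounded by its degrees is routable with congestion $1/\phi$. Anand~\cite[Theorem 1.5]{Anand} showed that any other graph has a set $S$, of at most half the volume, with $\partial(S)=O(\phi\log\log n)\vol(S)\log(M/\vol(S))$. He conjectured that the factor $\log\log n$ can be removed. Applying Theorem~\ref{thm:lower}(2) to the uniform demand shows that a factor $\Omega(\sqrt{\log\log n})$ is necessary.

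\subsection{Cut player}\label{sec:cutplayer}

If $\phi\le2/M$, then $\Phi(G)\ge\phi$ by connectivity and we return $A=V$. Otherwise set
\[c=1/(24000\phi),\qquad B=128,\qquad k=\lceil M/c\rceil .\]
Then $2\le k\le2M/c$ and $k=O(M)$. List the vertices in depth-first order of a spanning tree and lay them along $[0,M)$, giving $x$ an interval of length $d(x)$. Divide $[0,M)$ into $k$ equal \emph{blocks}. The game is played on the blocks, which makes its running time independent of $\phi$.

Let $P=I-\frac1k\one\one^\top\in\RR^{k\times k}$ and $Y_0=P$. Let $p$ be the least power of two with $p\ge\max(2,\ln k)$, and let $T=160p$. Take $D=\Theta(\log n)$ and $\ell=\Theta(k\log n)$ with sufficiently large constants. Round $t=1,\dots,T$ proceeds as follows.

\begin{enumerate}
\item Multiply $W=Y_{t-1}^p$ by a $k\times D$ standard Gaussian matrix. Rescale the product to a matrix $w$ whose rows satisfy $\frac1k\sum_i|w_i|^2=1$. Note that $\sum_iw_i=0$.
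\item Let $Z_t=\{i:|w_i|>B/2\}$. Project each $w_i$ onto the ball of radius $B/2$ and subtract the mean of the projections, obtaining $\bar w_i$. View $\bar w$ as a step function on $[0,M)$, and let $v(x)$ be its average over the interval of $x$. Then $v$ is centered, $\|v\|\le1$ and $\|v\|_\infty\le B$.
\item Send $v$ to the matching player. It either ends the game or returns a \emph{valid answer}. This is a flow $F$ of polylogarithmic dimension with $\|\dv F\|_\infty$ polylogarithmic, such that
\[\|F\|_\infty\le2c\qquad\text{and}\qquad\ip v{K_Fv}\le1/20 .\]
\item Sample $\ell$ independent \emph{particles}. A particle starts at a uniform point of $[0,M)$, which determines a block $i$ and a vertex $x_0$. It follows the momentum walk of $F$ for a uniform time in $[0,1]$. It then picks a uniform point in the interval of its last vertex, which determines a block $i'$. Let $L_t$ be the Laplacian of the graph with an edge $\{i,i'\}$ of weight $k/\ell$ for each particle.
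\item Set $N_t=\frac19(L_t+\diag(\one_{Z_t}))$, $\;Q_t=P(I-N_t/p)P$, and $Y_t=Q_tY_{t-1}Q_t$. The matrix $Y_t$ is kept as a product.
\end{enumerate}

\subsection{Matching player}\label{sec:matchplayer}

Let $\beta_j=2^j/B$, and let $J=\Theta(\log\log n)$ be the least integer with $\beta_J\ge600\sqrt{\ln n}$. Set
\[\kappa=c/\sqrt J,\qquad\epsilon=10^{-8},\qquad\eta=1/(3J),\qquad\eta_0=2\epsilon\eta/B^2 .\]
Call a partition \emph{efficient} if $H(\cP)\ge\eta_0+\epsilon\kappa\cut(\cP)/M$. An efficient partition satisfies Case (1) of Theorem~\ref{thm:step}. We search for one with the following lemma, proved in Appendix~\ref{app:part}.

\begin{lemma}[Gaussian partitions]\label{lem:part}
For a field $z$ and $s>0$, there is a random partition $\cP$ with $\EE\cut(\cP)\le sM\TV(z)$ and $\EE H(\cP)\ge\cI_s(z)$. It can be sampled w.h.p.\ in $\tO(DM)$ time.
\end{lemma}

On input $v$, the matching player does the following.
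\begin{enumerate}
\item Set $r_0=v$. For $j=1,\dots,J$, apply Lemma~\ref{lem:split} to $r_{j-1}$ with parameters $\beta_j,\eta,\kappa$. Call the output $z_j,F_j$, and set $r_j=r_{j-1}-z_j$.
\item For each pair $1\le j\le i\le J$, sample $\Theta(\eta_0^{-1}\log^2n)$ partitions from Lemma~\ref{lem:part} with $z=z_j$ and $s=\beta_i$. If one of them is efficient, output it and end the game.
\item Otherwise return the concatenated flow $F=(F_1,\dots,F_J)$, with values in $\RR^{JD}$.
\end{enumerate}
Since $\|r_j\|_\infty\le3^jB$ is polylogarithmic, Lemma~\ref{lem:split} applies, and the player takes $\tO(M)$ time.

\section{Analysis of the game}\label{sec:analysis}

We first show that the matching player gives valid answers. Sections~\ref{sec:potential} and~\ref{sec:expander} then use nothing about this player except validity.

\subsection{The answer is valid}

The following inequality says that a subgaussian field can correlate with $z$ only if $z$ carries information.

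\begin{lemma}\label{lem:info}
For a centered field $h$, a field $z$ and $s>0$,
\[\ip hz\le\sqrt{2\cI_s(z)}\,\big(\sg h\,\|z\|+\|h\|/s\big).\]
\end{lemma}
\begin{proof}
Let $\xi=sz(x)+g$, $\hat z=\EE[z(x)\mid\xi]$ and $\hat h=\EE[h(x)\mid\xi]$. Then
\[\ip hz=\EE[\hat h\cdot\hat z]+\EE[h(x)\cdot(z(x)-\hat z)].\]
Fact~\ref{fact:sg}, applied to the law of $x$ given $\xi$, yields $\EE|\hat h|^2\le2\sg h^2\,\cI_s(z)$. Also $\EE|\hat z|^2\le\|z\|^2$. Apply Cauchy--Schwarz to both terms, using \eqref{eq:mmse} for the second.
\end{proof}

\begin{lemma}\label{lem:valid}
W.h.p., the matching player outputs an efficient partition or a valid answer.
\end{lemma}
\begin{proof}
We have $\|F\|_\infty\le2\kappa\sqrt J=2c$, and $\|\dv F_j\|_\infty\le\beta_j\|r_j\|_\infty+1$ is polylogarithmic. It remains to bound $\ip v{Kv}$ for $K=K_F$.

\emph{The scales share one unit of energy.} Put $e_j=\|z_j\|^2+\frac\kappa{\beta_j}\TV(z_j)+\eta$. By Lemma~\ref{lem:split},
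\[\|r_{j-1}\|^2-\|r_j\|^2=\|z_j\|^2+2\ip{z_j}{r_j}\ge e_j-3\eta .\]
Summing over $j$ gives
\begin{equation}\label{eq:energy}
\textstyle\sum_je_j+\|r_J\|^2\le1+3J\eta=2 .
\end{equation}

\emph{Each scale carries little information.} Fix $j\le i$ and suppose that $\cI_{\beta_i}(z_j)\ge2\eta_0+\epsilon\kappa\beta_i\TV(z_j)$. By Lemma~\ref{lem:part}, the variable $H(\cP)-\epsilon\kappa\cut(\cP)/M$ has mean at least $2\eta_0$. It never exceeds $\ln n$, so it is at least $\eta_0$ with probability at least $\eta_0/\ln n$. Step 2 then finds an efficient partition w.h.p. We may therefore assume that the supposition fails for all $j\le i$. As $2\eta_0\le\epsilon\beta_i\beta_j\eta$, this gives
\begin{equation}\label{eq:lowinfo}
\cI_{\beta_i}(z_j)\le\epsilon\beta_i\beta_je_j\qquad(j\le i).
\end{equation}

\emph{The walk makes each scale subgaussian.} Lemma~\ref{lem:walk}(3) gives $\sg{K\dv F_j}\le1$. The centered field $\beta_jr_j-\dv F_j$ is bounded by $1$, so its image under $K$ also has subgaussian norm at most $1$. Hence $\sg{Kr_j}\le2/\beta_j$ for $j\ge1$. The same holds for $j=0$, since $\|v\|_\infty\le B=1/\beta_0$. It follows that $\sg{Kz_i}\le2/\beta_{i-1}+2/\beta_i=6/\beta_i$.

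\emph{Summing over pairs of scales.} For $j\le i$, apply Lemma~\ref{lem:info} with $h=Kz_i$, $z=z_j$ and $s=\beta_i$. By \eqref{eq:lowinfo},
\[
\ip{Kz_i}{z_j}\le\sqrt{2\epsilon\beta_i\beta_je_j}\cdot\frac{6\sqrt{e_j}+\sqrt{e_i}}{\beta_i}\le7\sqrt{2\epsilon}\;2^{-(i-j)/2}(e_i+e_j).
\]
Now $v-r_J=\sum_jz_j$ and $K$ is self-adjoint. Together with \eqref{eq:energy} this gives
\[
\ip{v-r_J}{K(v-r_J)}\le14\sqrt{2\epsilon}\cdot\frac{2\sum_je_j}{1-2^{-1/2}}\le300\sqrt\epsilon=0.03 .
\]
The rest of $\ip v{Kv}$ equals $\ip{Kr_J}{2v-r_J}$. By Fact~\ref{fact:sg} and \eqref{eq:energy}, it is at most $4\|Kr_J\|\le8\sqrt{2\ln n}/\beta_J<0.02$.
\end{proof}

\subsection{The potential decreases}\label{sec:potential}

For $S\subseteq V$, let $X_S$ be the set of blocks covered by intervals of vertices of $S$. Call a block \emph{mixed} if it meets intervals of both $S$ and $V\setminus S$. The tree paths between consecutive vertices of the depth-first order use each tree edge at most twice. So at most $2\partial(S)$ blocks are mixed.

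\begin{lemma}\label{lem:particles}
In a round with a valid answer, w.h.p.\ all of the following hold:
\begin{enumerate}
\item $0\preceq N_t\preceq I$;
\item $\one_{X_S}^\top L_t\one_{X_S}\le16\,\partial(S)$ for every $S\subseteq V$;
\item $\tr(WN_tW)\ge\tr(W^2)/30$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both end blocks of a particle are uniform, by Lemma~\ref{lem:walk}(1). By Chernoff bounds and Lemma~\ref{lem:walk}(2), w.h.p.\ each block occurs at most $4\ell/k$ times as an end, and each edge of $G$ is traversed by at most $4\ell c/M$ particles. The first bound gives $L_t\preceq8I$, and hence (1).

A particle whose end blocks are separated by $X_S$ either has a mixed end block or traverses an edge leaving $S$. The number of such particles is at most $(8\ell/k+4\ell c/M)\partial(S)\le16(\ell/k)\partial(S)$. This gives (2).

For (3), let $\sigma^2=\frac1k\sum_i|\bar w_i|^2$ and $\zeta^2=\frac1k\sum_{i\in Z_t}|w_i|^2$. The difference $w-\bar w$ is the centered version of the part removed by the projection, so its root mean square is at most $\zeta$. Thus $\sigma+\zeta\ge1$ and $\sigma^2+\zeta^2\ge1/2$. For one particle,
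\[\EE|\bar w_i-\bar w_{i'}|^2=2\sigma^2-2\ip v{Kv}\ge2\sigma^2-0.1 .\]
By Hoeffding's inequality, the average over the $\ell$ particles is w.h.p.\ at least $2\sigma^2-0.11$. Projection onto a ball does not increase distances, so
\[\tfrac1k\tr(w^\top N_tw)\ge\tfrac19(2\sigma^2-0.11+\zeta^2)\ge0.39/9 .\]
By the Johnson--Lindenstrauss lemma, w.h.p.\ the rows of $w$ reproduce all squared norms and squared distances of the rows of $W$ within a factor $1\pm0.1$, up to a common scaling. Since $N_t$ is a Laplacian plus a nonnegative diagonal matrix, $\tr(WN_tW)/\tr(W^2)\ge\frac{0.9}{1.1}\cdot\frac{0.39}9\ge\frac1{30}$.
\end{proof}

\begin{lemma}\label{lem:gap}
After $T$ rounds with valid answers, w.h.p.\ every $f\in\RR^k$ orthogonal to $\one$ satisfies
\[\frac1T\sum_{t=1}^Tf^\top\big(L_t+\diag(\one_{Z_t})\big)f\ge|f|^2/80 .\]
\end{lemma}
\begin{proof}
We work in the subspace $\one^\perp$. There $Q_t=I-E_t$, where $E_t=PN_tP/p$ satisfies $0\preceq E_t\preceq I/p$. Let $\psi(t)=\tr(Y_t^{2p})$.

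For symmetric matrices $Q,Y$ and a power of two $a$, we have $\tr((QYQ)^a)\le\tr(Q^aY^aQ^a)$ \cite[Theorem A.2]{OSVV}. Also $Q_t^{4p}\preceq e^{-4pE_t}\preceq I-\frac34pE_t$. With $W=Y_{t-1}^p$, Lemma~\ref{lem:particles} gives
\[\psi(t)\le\tr(WQ_t^{4p}W)\le\psi(t-1)-\tfrac34\tr(WN_tW)\le(1-\tfrac1{40})\psi(t-1).\]
Hence $\psi(T)\le ke^{-4p}\le e^{-3p}$, and all eigenvalues of $Y_T$ are below $1/4$. It follows that $|Q_1\cdots Q_Tf|^2=f^\top Y_Tf\le|f|^2/4$, so $|f-Q_1\cdots Q_Tf|^2\ge|f|^2/4$.

On the other hand, for any $u\in\one^\perp$, convexity of the square in an eigenbasis of $E_t$ gives
\[|f-Q_tu|^2=|(I-E_t)(f-u)+E_tf|^2\le|f-u|^2+f^\top E_tf .\]
Iterating from $u=f$ shows that $\frac1p\sum_tf^\top N_tf\ge|f|^2/4$. The lemma follows since $9p/(4T)\ge1/80$.
\end{proof}

\subsection{Extracting an expander}\label{sec:expander}

Let $\Gamma=4000c=1/(6\phi)$. Let $a_i$ be the fraction of rounds in which $i\in Z_t$. By Markov's inequality $|Z_t|\le4k/B^2$, so $\sum_ia_i\le4k/B^2$. View $a$ as a step function on $[0,M)$, and let $q(x)$ be $200$ times its integral over the interval of $x$. Then
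\begin{equation}\label{eq:q}
q(x)\le200\,d(x)\qquad\text{and}\qquad q(V)\le800M/B^2\le M/16 .
\end{equation}

\begin{lemma}\label{lem:cert}
After $T$ rounds with valid answers, w.h.p.\ every $S$ with $\vol(S)\le M/2$ satisfies $\vol(S)\le q(S)+\Gamma\,\partial(S)$.
\end{lemma}
\begin{proof}
Let $X=X_S$, so $|X|\le k/2$, and let $f=\one_X-\frac{|X|}k\one$. Then $|f|^2\ge|X|/2$ and $\sum_ia_if_i^2\le a(X)+2|X|/B^2$. Lemmas~\ref{lem:particles}(2) and~\ref{lem:gap} give
\[16\,\partial(S)+a(X)\ge\Big(\frac1{160}-\frac2{B^2}\Big)|X|\ge\frac{|X|}{200}.\]
At most $2\partial(S)$ blocks are mixed, and each block has length $M/k\le c$. Therefore
\[\vol(S)\le\frac Mk\big(|X|+2\partial(S)\big)\le200\frac Mk\,a(X)+3202\,c\,\partial(S)\le q(S)+\Gamma\,\partial(S).\qedhere\]
\end{proof}

\begin{lemma}[Trimming]\label{lem:trim}
Suppose the conclusion of Lemma~\ref{lem:cert} holds. In $\tO(M)$ time we can w.h.p.\ split $V$ into $A$ and a possibly empty set $R$ such that $\vol(R)\le M/2$, $\Phi(G\{A\})\ge\phi$, and $\partial(R)\le\min\{\phi M,\,2400\phi\vol(R)\}$.
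\end{lemma}
\begin{proof}
Give each edge of $G$ capacity $\Gamma$. Join each $x$ to a source with capacity $q(x)$ and to a sink with capacity $d(x)/4$. The values $q(x)$ are multiples of $1/(Tk)$, so Theorem~\ref{thm:fair} applies. Let $R$ and $A$ be the vertices on the source side and on the sink side of the fair cut.

Conservation of flow at $R$ gives $\Gamma\partial(R)+\vol(R)/4\le2q(R)$. With \eqref{eq:q}, this proves the bounds on $\vol(R)$ and $\partial(R)$. Conservation at a set $S\subseteq A$ gives
\[\Gamma|E(S,R)|+q(S)\le2\Gamma|E(S,A\setminus S)|+\vol(S)/2 .\]
If $\vol(S)\le\vol(A)/2$, then Lemma~\ref{lem:cert} yields $\vol(S)\le3\Gamma|E(S,A\setminus S)|+\vol(S)/2$. That is, $|E(S,A\setminus S)|\ge\phi\vol(S)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:step} and \ref{thm:conductance}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Play the game. An efficient partition gives Case (1), because $\eta_0=\Omega(1/J)$ and $1/(\epsilon\kappa)=O(\phi\sqrt J)$. If none is found, then w.h.p.\ all answers are valid by Lemma~\ref{lem:valid}, and Lemmas~\ref{lem:cert} and~\ref{lem:trim} give Case (2).

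There are $O(\log n)$ rounds. In each of them, computing $w$ takes $O(pTD)$ multiplications of a vector by some $Q_t$, at cost $\tO(k)$ each. The matching player takes $\tO(M)$ time. By Lemma~\ref{lem:walk}(4), the particles take $\tO(k(1+c))=\tO(M)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conductance}]
We may assume that $G$ is connected. For a given $\phi$, use the same cut player with a simpler matching player. It applies Lemma~\ref{lem:split} once, with $r=v$, $\beta=120\sqrt{\ln n}$, $\kappa=c$ and $\eta=1/2$. As in Lemma~\ref{lem:valid}, $\sg{K(v-z)}\le2/\beta$. If $\|z\|\le1/40$, then
\[\ip v{Kv}\le2\sqrt{2\ln n}/\beta+\|z\|\le1/20,\]
so $F$ is a valid answer.

Otherwise $z$ is centered with $\|z\|>1/40$, $\|z\|_\infty\le2B$ and $\TV(z)\le\beta/c$. Let $f=g\cdot z$ for a standard Gaussian $g$, and let $\Delta=\EE_{x,y\sim\pi}|f(x)-f(y)|$. The bounds on $z$ give $\EE_g\Delta=\Omega(1)$, $\EE_g\Delta^2=O(1)$ and $\EE_g\TV(f)\le\beta/c$. By the Paley--Zygmund and Markov inequalities, $\TV(f)/\Delta=O(\beta/c)$ with constant probability. For the threshold sets $S_\tau=\{f>\tau\}$ we have
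\[\TV(f)=\int\frac{\partial(S_\tau)}M\,d\tau,\qquad\Delta\le2\int\min\{\pi(S_\tau),1-\pi(S_\tau)\}\,d\tau .\]
So the best threshold cut over $O(\log n)$ samples of $g$ w.h.p.\ has conductance $O(\beta/c)=O(\phi\sqrt{\log n})$. The matching player outputs this cut and ends the game.

If the game lasts $T$ rounds, Lemma~\ref{lem:trim} either gives $R=\emptyset$, so that $\Phi(G)\ge\phi$, or gives a cut of conductance $O(\phi)$. Run this procedure for all powers of two $\phi\in(2/M,1]$ and return the best cut found, or an arbitrary cut if there is none. If $\Phi(G)<1$, one of these values lies in $(\Phi(G),2\Phi(G)]$ and produces the required cut. If $\Phi(G)=1$, every cut is optimal.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:main}}\label{app:rec}

Isolated vertices form their own clusters. Maintain a family of disjoint \emph{active} sets, starting with the set of all other vertices. Split every active set into its connected components, which cuts no edges. Apply Theorem~\ref{thm:step} to $G\{U\}$ for an active component $U$. In Case (1), replace $U$ by the parts of $\cP$. In Case (2), output $A$ as a cluster and replace $U$ by $U\setminus A$. Every cluster that is output satisfies $\Phi(G\{A\})\ge\phi$.

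Consider the sum of $\vol(U)\ln\vol(U)$ over the active sets. It starts at $2m\ln(2m)$, never increases and is never negative. A call ending in Case (1) decreases it by exactly $\vol(U)H(\cP)$. So these calls together cut $O(\phi\sqrt{\log\log n}\cdot m\log n)$ edges, and their volumes sum to $O(m\log n\log\log n)$.

A call ending in Case (2) has $\vol(U)\le2\vol(A)$, and the sets $A$ are disjoint. So the volumes of these calls sum to at most $4m$, and they cut at most $4\phi m$ edges. Each call takes $\tO(\vol(U))$ time, for a total of $\tO(m)$. A union bound over the calls completes the proof.\qed

\section{Proof of the Splitting Lemma}\label{app:split}

Form a network $G^+$ by giving each edge of $G$ capacity $\kappa$ and joining each $x$ to a new vertex $\star$ with capacity $d(x)/2$. For $S\subseteq V$ we have $\capa(S)=\kappa\partial(S)+\vol(S)/2$. Apply Theorem~\ref{thm:approx} to $G^+$. Replace the $O(\log n)$ sets that contain $\star$ by their complements, and discard empty sets. Now $\mathcal C$ consists of subsets of $V$, and each vertex still lies in $O(\log n)$ of them.

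Let $\rho=2\alpha\sqrt D\,\beta(\Lambda^2+\eta)$. For $S\in\mathcal C$ and a signed coordinate vector $\theta\in\RR^D$, define the \emph{test field}
\[y_{S,\theta}=\frac{\rho M}{\capa(S)}\,\one_S\,\theta .\]
Write $\res(z,F)=\beta(r-z)-\dv F$. If $\|z\|_\infty\le\Lambda$ and $\|F\|_\infty\le\kappa$, then
\[|\ip{y_{S,\theta}}{\res(z,F)}|\le\rho\,\frac{2\beta\Lambda\vol(S)+\kappa\partial(S)}{\capa(S)}\le\rho(4\beta\Lambda+1).\]

Run the multiplicative weights algorithm with the test fields as experts. In iteration $t$ it proposes a convex combination $y_t$ of them. Let $z_t(x)$ be the projection of $y_t(x)$ onto the ball of radius $\Lambda$. Let $F_t(x,x')$ be the vector of length $\kappa$ in the direction of $y_t(x)-y_t(x')$, or zero if this difference is zero. Expert $y$ gains $\ip y{\res(z_t,F_t)}$. An iteration takes $\tO(M)$ time.

Since $r(x)$ lies in the ball, $(y_t(x)-z_t(x))\cdot(r(x)-z_t(x))\le0$. Projection also gives $\TV(z_t)\le\TV(y_t)$. Therefore
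\[
\ip{y_t}{\res(z_t,F_t)}=\beta\ip{y_t}{r-z_t}-\kappa\TV(y_t)\le\Psi(z_t),\quad\text{where }\Psi(z)=\beta\ip z{r-z}-\kappa\TV(z).
\]
The standard regret bound for gains in $[-w,w]$ and $N$ experts is $O(w\sqrt{\ln N/t})$ per iteration after $t$ iterations. So polylogarithmically many iterations bring the average regret below $\beta\eta$. Let $\bar z,\bar F$ be the averages of the $z_t$ and the $F_t$. As $\res$ is affine and $\Psi$ is concave,
\begin{equation}\label{eq:mwu}
\max_{S,\theta}\,\ip{y_{S,\theta}}{\res(\bar z,\bar F)}\le\Psi(\bar z)+\beta\eta .
\end{equation}

The left side of \eqref{eq:mwu} is nonnegative, because the tests come with both signs. This gives $\frac\kappa\beta\TV(\bar z)\le\ip{\bar z}{r-\bar z}+\eta$.

The right side is at most $\beta(\Lambda^2+\eta)$. Consider the demand that is $d(x)\res(\bar z,\bar F)(x)$ at each $x\in V$ and is balanced at $\star$. By \eqref{eq:mwu}, each of its coordinates puts at most $\capa(S)/(2\alpha\sqrt D)$ in absolute value on every $S\in\mathcal C$. Route each coordinate in $G^+$ with congestion $1/\sqrt D$, using Theorem~\ref{thm:approx}. The resulting vector on each edge of $G^+$ has norm at most the capacity of that edge. Add its restriction to $G$ to $\bar F$, and call the sum $F$. Then $\|F\|_\infty\le2\kappa$. The remaining residual at $x$ is the flow on $\{x,\star\}$ divided by $d(x)$, so $\|\res(\bar z,F)\|_\infty\le1/2$.

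Finally, let $z=\bar z-\EE_\pi\bar z$, so that $\|z\|_\infty\le2\Lambda$. Since $r$ and $\dv F$ are centered, $\res(z,F)$ is the centered version of $\res(\bar z,F)$, and hence is bounded by $1$. Centering preserves $\TV$ and does not decrease $\ip z{r-z}$.\qed

\section{Gaussian Partitions}\label{app:part}

We prove Lemma~\ref{lem:part}. Let $p_x$ be the density of the Gaussian $N(sz(x),I)$. Consider triples $(\xi,\tau,C)$, where $\xi\in\RR^D$, $\tau>0$, and $C$ is a connected component of the subgraph induced by $\{x:p_x(\xi)\ge\tau\}$. Let $\lambda$ be Lebesgue measure on $(\xi,\tau)$ times counting measure on $C$. For each $x$, the triples with $x\in C$ have measure $\int p_x=1$, so $\lambda$ is finite. Draw an infinite sequence $\mathcal R$ of independent triples with law proportional to $\lambda$. Assign each vertex to the first triple that contains it. Let $\cP$ group the vertices by their triple.

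\emph{Cut edges.} Let $\{x,y\}$ be an edge, and let $\delta$ be the total variation distance between $p_x$ and $p_y$. Then $\delta\le s|z(x)-z(y)|/2$. Adjacent vertices of an induced subgraph lie in the same component, so the triples containing both $x$ and $y$ have measure $\int\min(p_x,p_y)=1-\delta$. Those containing at least one of them have measure $1+\delta$. The edge is therefore cut with probability $2\delta/(1+\delta)\le s|z(x)-z(y)|$.

\emph{Entropy.} For fixed $x$, the point $\xi$ of its triple has density $p_x$. Draw $x\sim\pi$ independently of $\mathcal R$. Given $\mathcal R$, the point $\xi$ is a function of the part containing $x$. Hence
\[\cI_s(z)=I(x;\xi)\le I(x;\xi,\mathcal R)=I(x;\xi\mid\mathcal R)\le\EE H(\cP).\]

\emph{Sampling.} In one \emph{trial}, draw $x\sim\pi$, then $\xi\sim p_x$, then $\tau$ uniformly from $[0,p_x(\xi)]$. Also draw $U$ uniformly from $[0,1]$. Explore the component $C$ of $x$, and reject as soon as the discovered vertices have volume more than $1/U$. A triple is proposed with density $\vol(C)/M$ relative to $\lambda$ and is accepted with probability $1/\vol(C)$. So a trial outputs a triple according to $\lambda/M$, and the accepted triples form the sequence $\mathcal R$.

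Each trial covers a given vertex with probability $1/M$, so $O(M\log n)$ trials cover all vertices w.h.p. A trial costs $O(D\min\{M,1/U\})$. This has mean $\tO(D)$ and is always $O(DM)$. By a Chernoff bound the total time is $\tO(DM)$ w.h.p.\qed

\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Notation in this appendix is local. Let $J$ be large, $D=4^J-1$ and $Q=2^{6J}$. For $0\le j<J$ and $4^j\le i<4^{j+1}$, put $q_i=Q/2^j$. Let $\TT=\prod_{i=1}^D\mathbb Z_{q_i}$ with the uniform measure. Then $\sum_iq_i^2=3JQ^2$, so the Euclidean diameter of this torus is of order $Q\sqrt J$. We first show that its isoperimetry is nevertheless governed by $Q$ alone. We then build a bounded-degree graph that has the same cuts, up to constants, and in which paths move at bounded Euclidean speed.

\subsection{Isoperimetry of the torus}

\begin{lemma}\label{lem:torus}
Let $A\subseteq\TT$ have density $\mu\in(0,0.6]$. For uniform $\gamma\in\TT$ and $g\in\{-1,0,1\}^D$, the probability $\mathcal E(A)=\Pr[\one_A(\gamma)\ne\one_A(\gamma+g)]$ is $\Omega(\mu\ln(1/\mu)/Q)$.
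\end{lemma}
\begin{proof}
Let $k=\ln(1/\mu)$, so that $0.51\le k\le D\ln Q=o(Q)$. Let $a\ge0$ be the largest integer with $4^a\le\max(1,k/4)$, and let $b=Q/2^a$. Then $b^2\le16Q^2/k$. Cut each cycle of length greater than $b$ into arcs of $b$ vertices. This divides $\TT$ into equal boxes. The logarithm of their number is zero if $a=0$, and otherwise is at most $\sum_{j<a}3\cdot4^j(a-j)\ln2\le4^a\le k/4$.

Let $\mathcal L$ be the grid Laplacian, $\ip h{\mathcal Lh}=\sum_i\EE(h(\gamma+e_i)-h(\gamma))^2$, and let $\Ent(f)=\EE[f\ln(f/\EE f)]$. A path with at most $b$ vertices satisfies the logarithmic Sobolev inequality with constant $O(b^2)$, and this inequality tensorizes~\cite{DSC}. Apply it in each box and use the chain rule for entropy. For $h\ge0$ and an absolute constant $C$ we get
\[
\|h\|_2^2\ln\frac{\|h\|_2^2}{\|h\|_1^2}\le\Ent(h^2)\le Cb^2\ip h{\mathcal Lh}+\frac k4\|h\|_2^2 ,
\]
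where the first inequality is Jensen's.

Take $h=e^{-t\mathcal L}\one_A$ and $u(t)=\|h\|_2^2$, so that $\|h\|_1=u(0)=\mu$. As long as $u\ge0.9\mu$, the logarithm on the left is at least $3k/4$. During that time $-u'=2\ip h{\mathcal Lh}\ge ku/(Cb^2)$. Hence $u(t)\le0.9\mu$ for some $t=O(Q^2/k^2)$. Choose a power of three $s=\Theta(Q/k)$ with $s\ge3$ and $s^2\ge2t$. The eigenvalue of $\mathcal L$ at frequency $\xi\in[-\pi,\pi]^D$ is at most $|\xi|^2$, so
\begin{equation}\label{eq:fourier}
\sum_\xi\min(1,s^2|\xi|^2)\,|\widehat{\one_A}(\xi)|^2\ge\mu-u(t)\ge\mu/10 .
\end{equation}

Let $y=\sum_{0\le l<\log_3s}3^lg^{(l)}$, where the $g^{(l)}$ are independent copies of $g$. The coordinates of $y$ are independent and uniform on $s$ consecutive integers. So its characteristic function has modulus
\[\prod_i\Big|\frac{\sin(s\xi_i/2)}{s\sin(\xi_i/2)}\Big|\le\exp\Big(-\Omega\big(\textstyle\sum_i\min(1,s^2\xi_i^2)\big)\Big)\le1-\Omega\big(\min(1,s^2|\xi|^2)\big).\]
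By Parseval's identity and \eqref{eq:fourier}, $\Pr[\one_A(\gamma)\ne\one_A(\gamma+y)]=\Omega(\mu)$. But $y$ is a sum of fewer than $s$ steps, each distributed as $g$. By translation invariance and a union bound, this probability is at most $s\,\mathcal E(A)$.
\end{proof}

\subsection{The graph}

By~\cite{LPS}, there is a simple $30$-regular graph $X$ on $n_0$ vertices, with $e^{2D}\le n_0\le e^{O(D)}$, girth $\Theta(D)$, and second largest adjacency eigenvalue at most $2\sqrt{29}$. By Petersen's theorem it has a $2$-factor. Label the $n_0$ edges of the $2$-factor by independent uniform vectors $g_{xy}=-g_{yx}\in\{-1,0,1\}^D$, and label all other edges $0$. With positive probability, both of the following hold.
\begin{enumerate}
\item[(a)] Each vector of $\{-1,0,1\}^D$ labels at least $n_0/(2\cdot3^D)$ edges of the $2$-factor, under a fixed orientation.
\item[(b)] Along every path of $X$ shorter than the girth, the sum of the labels has norm $O(D)$.
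\end{enumerate}
Property (a) follows from a Chernoff bound. For (b), the inner product of such a sum with a fixed unit vector exceeds $CD$ with probability $e^{-\Omega(C^2D)}$, by Hoeffding's inequality. Take a union bound over the $e^{O(D)}$ paths and a $\frac12$-net of the sphere of size $5^D$.

Let $G$ have vertex set $V(X)\times\TT$ and an edge between $(x,\gamma)$ and $(y,\gamma+g_{xy})$ for every edge $xy$ of $X$. It is $30$-regular. Its number of vertices satisfies $\ln n=\Theta(D\log D)\le Q$, so $J=\Theta(\log\log n)$. We prove the theorem with $\rho=\Theta(1/Q)$.

\emph{Cuts.} The edges outside the $2$-factor form a $28$-regular graph with second eigenvalue at most $2\sqrt{29}+2<13$, and hence with edge expansion at least $1$. Each set $V(X)\times\{\gamma\}$ spans a copy of this graph.

Given $S$ with $0<|S|\le n/2$, let $A$ be the set of $\gamma$ for which $S$ contains more than half of $V(X)\times\{\gamma\}$. Let $S'=V(X)\times A$. Then $|S\triangle S'|\le\partial(S)$, and so $\partial(S')\le31\,\partial(S)$. If $|S\triangle S'|\ge|S|/10$, then $\partial(S)\ge|S|/10\ge|S|\ln n/(10Q)$. Otherwise the density of $A$ lies between $0.9|S|/n$ and $1.1|S|/n$. Property (a) and Lemma~\ref{lem:torus} then give
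\[\partial(S')\ge n\,\mathcal E(A)/2=\Omega\big(|S|\ln(n/|S|)/Q\big).\]
This proves the first claim of (1).

For a partition, sum this bound over the parts of measure at most $1/2$. At most one part $S_0$ is larger. Its contribution to the entropy is at most $1-\pi(S_0)$, which is at most $1/\ln2$ times the contribution of the other parts. This proves the second claim.

\emph{Embeddings.} A shortest path in $G$ projects to a non-backtracking walk in $X$. Cut this walk into pieces just shorter than the girth. Each piece is a path, so by (b) the labels along a shortest path of length $L$ sum to a vector of norm $O(L+D)$. Define
\[v(x,\gamma)=\frac1{Q\sqrt{3J}}\Big(q_i\cos\frac{2\pi\gamma_i}{q_i},\;q_i\sin\frac{2\pi\gamma_i}{q_i}\Big)_{i=1}^D .\]
These are unit vectors with mean zero. Any two vertices $u,u'$ satisfy
\[|v(u)-v(u')|^2\le2|v(u)-v(u')|=O\Big(\frac{\mathrm{dist}_G(u,u')+D}{Q\sqrt J}\Big).\]

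Consider a weighted graph with the same degrees as $G$ and conductance $\Omega(1)$. By Cheeger's inequality it has spectral gap $\Omega(1)$. So the weighted average of $|v(u)-v(u')|^2$ over its edges is $\Omega(1)$. Since $D=o(Q)$, the average distance in $G$ between the endpoints of these edges is $\Omega(Q\sqrt J)$. The two graphs have the same volume, so every embedding has average congestion $\Omega(Q\sqrt J)=\Omega(\sqrt{\log\log n}/\rho)$.\qed

\end{document}
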